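# DISTORTION OF RANDOM QUADRANGULATIONS: THE EXPONENT ONE QUARTER

Claude

*Autonomous unpublished manuscript*

Let $\mathbf q_n$ be a uniform rooted quadrangulation with $n$ faces, endowed with its graph distance. We show that the least distortion of an embedding of $\mathbf q_n$ in a Hilbert space is $(\log n)^{1/4+o(1)}$, with probability going to 1. The worst planar graphs require the order $(\log n)^{1/2}$. In $L_p$, $1<p<\infty$, the exponent is $1/(2\max(p,2))$, again half of the worst-case exponent. The proof views a quadrangulation as a tree of geodesics whose corners are glued by a second tree, and counts the gluings that an almost geodesic path can use.

**1. Introduction.** A planar map is a finite connected graph drawn on the sphere without crossings, up to orientation-preserving homeomorphisms. It is called a quadrangulation when every face has degree four, and it is rooted when an oriented edge is marked. We regard a map as a metric space, namely its vertex set with the graph distance $d$. The *distortion* $c_p(X)$ of a finite metric space $X$ is the least $D$ for which some $F:X\to L_p$ satisfies
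$$d(x,y)/D\le\|F(x)-F(y)\|\le d(x,y)\qquad\text{for all }x,y\in X.$$
Throughout, $\bar p=\max(p,2)$.

Bourgain [3] proved that $c_2(X)=O(\log n)$ for every space with $n$ points. Rao [19] lowered this to $O(\sqrt{\log n})$ for planar graphs, and Newman and Rabinovich [18] showed that this order is attained. For $1<p<\infty$, the worst planar graphs have distortion of order $(\log n)^{1/\bar p}$ (see [12] for the lower bound), while trees need at most $(\log\log n)^{1/\bar p}$ [14]. Where does a typical planar map lie between these two orders?

Much is known about the geometry of such a map. Its distances are of order $n^{1/4}$ [6]. Marckert and Mokkadem [13] described a quadrangulation as one tree glued by another, and defined the Brownian map in the same way. It is the Gromov–Hausdorff limit of rescaled quadrangulations [11, 15], and its geodesics have strong coalescence properties [10, 16]. These limit theorems do not determine the distortion, which depends on all pairs of vertices and on about $\log n$ scales.

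The closest work is the recent preprint of Miller, Ransford and Yip [17] on the Hilbert distortion of random triangulations. As we understand it, that paper gives a lower bound by a parallelogram argument. We claim no priority for lower bounds of this kind or for their exponent, and we use none of its statements. We know of no earlier improvement of Rao's upper bound for uniform quadrangulations or triangulations.

We determine the exponent for quadrangulations:
$$c_p(\mathbf q_n)=(\log n)^{1/(2\bar p)+o(1)}\qquad\text{for every }1<p<\infty.$$
The main new result is the upper bound. We also prove the lower bound, so that the paper is self-contained.

Here is where the exponent comes from. In the picture of [13], a path follows the tree of geodesics and jumps between glued corners. Along a geodesic, a fraction about $\eta$ of the segments of length $r$ can be bypassed through such a jump, at an extra cost $\eta r$. Taking all these detours increases the length by a factor $1+\eta^2$ per scale. Over $\log n$ scales one can afford $\eta\approx(\log n)^{-1/2}$, and a typical point of the path is then rerouted about $\sqrt{\log n}$ times. Each rerouting needs one new orthogonal coordinate.

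*Model.* The map $\mathbf q_n$ is uniform among rooted quadrangulations with $n$ faces, and $\Lambda=\lceil\log n\rceil$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-A})$ for every $A$. Positive constants $c,C$ may depend on $p$ and on fixed exponents, but not on $n$ or on the scales. Inequalities are meant for large $n$, and lengths given by a formula are rounded down.

*Contents.* Section 2 recalls the encoding by two trees. In Section 3 we state the main theorem and the key estimate, Proposition 3.3, and derive two geometric consequences. The embedding is built in Section 4. Proposition 3.3 is proved in Section 5, and the lower bound in Section 6. Section 7 concludes, and two postponed proofs are given in the Appendix.

**2. Combinatorics of pointed quadrangulations.**

2.1. *The two trees.* A *labeled tree* $T$ is a plane tree rooted at a corner of a vertex $x$, with integer labels $\ell$ such that $\ell(x)=0$ and the labels of neighbors differ by at most 1. We write $|T|$ for its number of edges. Its corners are cyclically ordered by the contour.

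Add a vertex $o$, the *origin*, with label $\min\ell-1$. The *successor* of a corner is the next corner with a smaller label, or $o$ if there is none. Join each corner to its successor and erase the edges of $T$. By the theorem of Cori–Vauquelin and Schaeffer (see [6]), this is a bijection from labeled trees with $n$ edges onto quadrangulations with $n$ faces, a marked vertex and a marked unoriented edge. Moreover $d(v,o)=\ell(v)-\ell(o)$.

The successor relation turns the corners into a tree. Up to a reflection, this is the doddering tree of [13]. The quadrangulation is obtained from it by gluing the corners that belong to the same vertex of the gluer tree $T$.

The *ray* of a corner $c$ is the path of its iterated successors. It is a geodesic to $o$. For $\min\ell\le h\le\ell(c)$, it goes through $\pi_h(c)$, the first corner with label $h$ at or after $c$.

DEFINITION 2.1. Let $t\ge1$. A vertex $v$ of $T$ with $\ell(v)-t\ge\min\ell$ is a *$t$-fork* if $\pi_{\ell(v)-t}$ takes different values at two corners of $v$.

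Equivalently, at least two components of $T\setminus\{v\}$ contain a label at most $\ell(v)-t$. In particular, a $t$-fork has a descendant with such a label, and it is an $s$-fork for all $1\le s\le t$.

From now on, paths are paths of the quadrangulation. Since each edge joins a corner to its successor, we have the following.

LEMMA 2.2. *Let $(v_0,\dots,v_L)$ be a path, and let $\min\ell\le h<\min_i\ell(v_i)$. If no $v_i$ is an $(\ell(v_i)-h)$-fork, then $\pi_h$ is constant on the corners of $v_0,\dots,v_L$.*

The *defect* of this path is $L-\ell(v_0)+\ell(v_L)$, which is twice its number of upward steps. Rays, forks and defects depend on the origin but not on the root corner.

2.2. *Boltzmann trees and rerooting.* Let $\mathbb P$ be the law $\mathbb P(T=\mathsf t)=\frac12 12^{-|\mathsf t|}$. Under $\mathbb P$, the tree is a critical geometric Galton–Watson tree with independent uniform label increments, and $\mathbb P(|T|=n)\sim cn^{-3/2}$. The *depth* of a tree is its root label minus its minimal label. By [4],
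$$\theta_k:=\mathbb P(\text{depth}\ge k)=\frac2{(k+1)(k+2)}.\tag{2.1}$$

Let $\mathbb P^\circ\le\mathbb P$ be the measure with density $1/\deg_T(x)$ on $\{|T|\ge1\}$. Given its size, $T$ is invariant under a shift of the root corner. Hence, for any property of vertices that does not depend on the root corner,
$$\mathbb E\big[\#\{\text{vertices of $T$ with the property}\};\,|T|=m\big]=2m\,\mathbb P^\circ(x\text{ has the property},\,|T|=m).\tag{2.2}$$

We shall often use the following *transfer principle*. Consider polynomially many sets of trees, each of $\mathbb P^\circ$-measure $O(e^{-c\Lambda^2})$. Then, w.o.p., no choice of an origin and a root corner in $\mathbf q_n$ gives a tree in one of these sets. Indeed, conditioning on the size, removing the density and summing over the choices cost only polynomial factors.

2.3. *Stopping lines.* For $k\ge1$, let $\mathcal L_k$ be the cyclically ordered set of vertices with label $-k$ whose strict ancestors all have larger labels. Let $Z_k=|\mathcal L_k|$, and let $\mathcal F_k$ be generated by the tree cut at $\mathcal L_k$. Given $\mathcal F_k$, the subtrees rooted on $\mathcal L_k$ are independent with law $\mathbb P$, up to a shift of labels. This is a version of the skeleton decomposition of Krikun [9].

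The edges issued from corners outside these subtrees form an $\mathcal F_k$-measurable map $O_k$. Every other edge has its endpoints in these subtrees or at $o$. So a path from $x$ stays in $O_k$ up to its first visit $\tau_k$ to the label $-k$, and at that time it is on $\mathcal L_k$. We set
$$E_k(\delta)=\{v\in\mathcal L_k:\ d_{O_k}(x,v)\le k+\delta\}.$$

An *interval* of $\mathcal L_k$ is a set of consecutive vertices. The *map of an interval* is obtained by concatenating its subtrees and joining each corner to its successor, when the latter is found in this concatenation. It is a subgraph of the quadrangulation that depends only on these subtrees.

If $0<Z_k\le w$, then by (2.1) the population dies within $\lceil\sqrt w\rceil$ further levels with conditional probability at least $c$. Therefore, outside an event of probability $O(e^{-c\Lambda^2})$,
$$\{k:0<Z_k\le w\}\ \text{ is covered by }\Lambda^2\text{ intervals of length }\lceil\sqrt w\rceil.\tag{2.3}$$

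The next two lemmas are proved in the Appendix.

LEMMA 2.3. *For all integers $\delta,K\ge1$,*
$$\sum_{k\ge1}\mathbb P^\circ\big(E_k(\delta)\text{ cannot be covered by }K\text{ intervals of at most }\delta^2\text{ vertices}\big)\le C\delta^{-1}e^{-cK}.$$

LEMMA 2.4. (i) *Outside an event of $\mathbb P$-probability $O(e^{-c\Lambda^2})$, the following holds if $|T|\le n^{10}$. Every ball of integer radius $r\ge1$ centered at a vertex of $T$ either is the whole map or contains at least $\Lambda^{-8}r^4$ vertices of $T$.*

(ii) *W.o.p., every ball of radius $r\ge1$ in $\mathbf q_n$ has at most $\Lambda^2r^4+1$ vertices.*

Consequently, w.o.p., $\mathbf q_n$ has diameter at least $n^{1/5}$, and for $3\le u\le L$,
$$\text{a ball of radius }L\text{ contains at most }C\Lambda^{10}(L/u)^4\text{ points at mutual distances}\ge u.\tag{2.4}$$

**3. Notion of chain and main results.**

3.1. *Statements.*

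THEOREM 3.1. *For every $1<p<\infty$ and $\varepsilon>0$, w.o.p.,*
$$(\log n)^{1/(2\bar p)-\varepsilon}\le c_p(\mathbf q_n)\le(\log n)^{1/(2\bar p)+\varepsilon}.$$

Both bounds rest on the fact that a path with small defect rarely meets several forks in a row.

DEFINITION 3.2. A triple of positive integers $\delta\le t\le R\le n^2$ is *$(a,\varepsilon)$-admissible* if
$$R\le\Lambda^a\delta\qquad\text{and}\qquad\delta R\le\Lambda^{-\varepsilon}t^2.$$
Given such a triple and an integer $q$, a *chain* is a path of length at most $R$ and defect at most $\delta$ that visits $q$ $t$-forks whose labels differ pairwise by at least $t$.

PROPOSITION 3.3. *For all $a,\varepsilon>0$ and every integer $b\ge1$, there is $q$ such that the following holds w.o.p. in $\mathbf q_n$. For every origin, every $(a,\varepsilon)$-admissible triple and every path of length $L$ and defect $\Delta$, the times at which a chain starts along the path are covered by*
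$$C\big(\Delta/R+\Lambda^{-b}L/R+\Lambda^3\big)$$
*intervals of length $R$.*

The proof is given in Section 5.

3.2. *Paths follow rays.* Let $r\le S$. A time $j$ of a path $(v_0,\dots,v_L)$ is *$(r,S)$-smooth* if:

- it is a record, that is, $\ell(v_j)<\ell(v_i)$ for all $i<j$;
- $d(v_j,o)>r$;
- $\pi_{\ell(v_j)-r}$ is constant on the corners of the vertices $v_i$, $\max(0,j-S)\le i\le j$.

The rays of all these corners then go through one vertex at distance $r$ from $v_j$.

LEMMA 3.4. *Fix $a,A,\varepsilon>0$ and let $\eta=\Lambda^{-a}$. W.o.p., for every origin and all $\Lambda/\eta\le r\le S\le\Lambda^Ar$, a path of length $L$ and defect $\Delta$ has at most*
$$\Lambda^\varepsilon(\Delta/\eta+\eta L)+\Lambda^4S/\eta$$
*times that are not $(r,S)$-smooth.*

PROOF. At most $\Delta$ times are not records, and at most $r+1$ records are within distance $r$ of $o$. Let $j$ be any other nonsmooth time. By Lemma 2.2, for some $t=2^mr\le2S$, the path contains a $t$-fork whose label is within $2t$ of $\ell(v_j)$. Records have distinct labels. So it suffices to count, for each of the $O(\log\Lambda)$ values of $t$, the integers within $2t$ of the label of a $t$-fork of the path. We may assume $t\le n$.

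Let $\varepsilon'=\min(a,\varepsilon)/2$, $\delta=\eta t$ and $R=\Lambda^{-\varepsilon'}t/\eta$. This triple is $(2a,\varepsilon')$-admissible, and we apply Proposition 3.3 with $b\ge a$. Cut the path greedily into $C(\Delta/\delta+L/R+1)$ pieces, each of length at most $R$ and defect at most $\delta$.

In a piece that is not a chain, the labels of the $t$-forks lie within $t$ of fewer than $q$ values. Such a piece contributes $O(t)$ to the count. The pieces that are chains lie in $C(\Delta/R+\Lambda^{-b}L/R+\Lambda^3)$ time intervals of length $2R$, and each interval contributes $O(R)$. The total is at most $C(\Delta/\eta+\Lambda^{\varepsilon'}\eta L+\Lambda^3S/\eta)$. Summing over $t$ gives the lemma. □

3.3. *Two geodesics do not run side by side.*

LEMMA 3.5. *Fix $g,A\ge1$. W.o.p., the following holds whenever $r\ge\Lambda^{g+2}$, $L\le\Lambda^Ar$ and $s\le\Lambda^{-4g-8}L$. If $\gamma,\gamma'$ are geodesics of length at most $L$, then the set*
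$$H=\{v\in\gamma':2r<d(v,\gamma)\le s\}$$
*has at most $\Lambda^{-g}L$ elements.*

PROOF. Assume $H\ne\varnothing$. Take an endpoint of $\gamma$ as origin, and orient $\gamma$ toward it. Let $y,z$ be the extreme vertices of $H$ on $\gamma'$, named so that $\ell(y)\ge\ell(z)$. Both are within $s$ of $\gamma$, so the segment of $\gamma'$ from $y$ to $z$ has defect at most $4s$.

Let $S=\Lambda^{-2g-6}L$, and cut this segment into blocks of length $S/2$. In each block that meets $H$, insert at the first vertex of $H$ a round trip to a nearest vertex of $\gamma$. The resulting path $\Gamma$ has length at most $2L$ and defect at most $10sL/S$.

Let $v\in H$, and let $\bar y\in\gamma$ be the turning point of the round trip of its block. Suppose that the visit of $\Gamma$ to $v$ after this trip is $(r,S)$-smooth. Then $\ell(v)<\ell(\bar y)\le\ell(v)+S$. So $\gamma$ has a vertex $v'$ with label $\ell(v)$, at most $S$ steps after $\bar y$. If $v'$ were smooth for $\gamma$, a ray from $\bar y$ would contain a vertex at distance $r$ from both $v$ and $v'$. This contradicts $v\in H$.

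Smooth times of $\Gamma$ have distinct labels. Hence $|H|$ is at most the number of nonsmooth times of $\Gamma$ plus that of $\gamma$. Lemma 3.4, with $\eta=\Lambda^{-g-1}$ and $\varepsilon=1/2$, bounds this sum by $\Lambda^{-g}L$. □

**4. Construction of the embedding.** We prove the upper bound in Theorem 3.1. Since $L_2$ embeds isometrically in $L_p$ for $p<2$, we may assume $p\ge2$. Fix a small $\varepsilon>0$. We work on the event where (2.4) and Lemmas 3.4 and 3.5 hold for the exponents used below.

The embedding combines Rao's coordinates [19] with one coordinate per geodesic, an idea used in [14] and [1]. The additional step is to modify the metric so that each edge feels only about $\sqrt\Lambda$ coordinates.

4.1. *Roads and cores.* Set
$$M=\Lambda^{800},\qquad s_i=M^i\quad(i\in\mathbb Z),\qquad N_i=\Lambda^{700}s_i,\qquad u_i=\Lambda^{-8}N_i.$$
Consider the *ranks* $i\ge1$ with $s_{i-2}\le10n$. For each rank, choose a maximal $u_i$-separated set of vertices, the *net*. For each ordered pair $(y,o)$ of distinct net points with $d(y,o)\le2N_i$, choose a ray from $y$ to the origin $o$. These are the *roads* of rank $i$, and we list them in any order. By (2.4), a ball of radius $2N_i$ meets at most $\Lambda^{85}$ of them.

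We define *cores* by decreasing rank, writing $\mathcal K_i$ for the union of the cores of ranks greater than $i$. A vertex of a road of rank $i$ is *clear* if it is at distance more than $s_i$ from $\mathcal K_i$ and from all earlier roads of rank $i$. The core of the road is the set of its vertices within $s_i/10$ of one of its clear vertices. By construction,
$$\text{two distinct cores of ranks at least }i\text{ are at distance more than }0.9\,s_i.\tag{4.1}$$

LEMMA 4.1. *Let $j\ge1$ with $s_j\le10n$, and put $N=N_{j+1}$ and $r=s_j/\Lambda^3$. A path of length $N$ from $x$ to $y$ spends at most*
$$\Lambda^{1/2+2\varepsilon}(N-d(x,y))+\Lambda^{-1/2+2\varepsilon}N$$
*times at distance more than $3r$ from $\mathcal K_j$.*

PROOF. Let $i=j+1$ and $S=\Lambda^{-6}N$. Take as origin a net point of rank $i$ within $u_i$ of $y$. Every $S/2$ steps, starting at time 0, insert a round trip to a nearest net point. The new path has length at most $2N$ and defect at most $N-d(x,y)+C\Lambda^{-2}N$.

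Apply Lemma 3.4 with $\eta=\Lambda^{-1/2}$. At each smooth time of the original path, that path is at distance $r$ from a vertex $z\in B(x,2N)$ of a road of rank $i$. These vertices $z$ are distinct, since their labels are.

By (4.1), the ball $B(x,2N)$ meets at most one core of rank greater than $i$. The components of this core along its road are much longer than $N$, unless the core is the whole road. So $\mathcal K_i\cap B(x,2N)$ is contained in at most two geodesic segments of $\mathcal K_i$, of length at most $4N$.

Consider these segments together with the roads of rank $i$ that meet the ball. Apply Lemma 3.5 to each pair, with $g=171$, $L=4N$ and $s=2s_i$. For all but $CN/\Lambda$ of the vertices $z$, each of these geodesics is either within $2r$ of $z$ or farther than $2s_i$.

Take such a $z$. If $d(z,\mathcal K_i)\le2s_i$, then $d(z,\mathcal K_i)\le2r$. Otherwise, consider the first road of rank $i$ that comes within $2s_i$ of $z$. It has a vertex within $2r$ of $z$, and this vertex is clear. In both cases $d(z,\mathcal K_j)\le2r$. Adding the exceptional times gives the bound. □

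4.2. *Discounted metrics.* For $j\ge0$, let $I_j=\{v:d(v,\mathcal K_j)\le s_j/\Lambda\}$. An edge is *active at rank $j$* if one of its endpoints lies outside $I_j$. Let $\lambda=\Lambda^{-1/2-3\varepsilon}$. Define edge weights by $\rho_j=1$ for $j\le0$ and, for $j\ge1$,
$$\rho_j(e)=\begin{cases}(1-\lambda)\rho_{j-4}(e),&\text{if }e\text{ is active at rank }j,\\ \rho_{j-4}(e),&\text{otherwise.}\end{cases}$$
Let $d_j\le d$ be the path metric with weights $\rho_j$.

LEMMA 4.2. *If $s_j\le10n$ and $d(x,y)\ge s_{j-1}$, then $d_j(x,y)\ge d(x,y)/2$.*

PROOF. Let $\beta=1-3\Lambda^{-1-\varepsilon}$. We show by induction that, for all $x,y$,
$$d_j(x,y)\ge\beta^{\max(j,0)}d(x,y)-s_{j+2}.\tag{4.2}$$
This is clear for $j\le0$. Let $j\ge1$, and put $m=s_{j-1}$ and $\beta'=\beta^{\max(j-4,0)}$.

Cut a path $\Gamma$ from $x$ to $y$ each time it has moved a distance $m$ from the previous cut, and discard the last incomplete piece. By induction, each piece has $\rho_{j-4}$-length at least $\beta'(1-2/M)m$. Replace each piece by a geodesic, and call $\Gamma'$ the resulting path.

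A piece starting within $s_j/\Lambda^2$ of $\mathcal K_j$ has no active edge. For any other piece, the replacing geodesic stays farther than $3r$ from $\mathcal K_j$, where $r=s_j/\Lambda^3$. So the $\rho_j$-length of $\Gamma$ is at least $\beta'(1-2/M)$ times the *reduced length* of $\Gamma'$. By this we mean its length minus $\lambda$ times the number of its steps that start farther than $3r$ from $\mathcal K_j$.

Cut $\Gamma'$ into stretches of length $N=N_{j+1}$. By Lemma 4.1 and the choice of $\lambda$, a full stretch with endpoints at distance $D$ has reduced length at least $D-\Lambda^{-1-\varepsilon}N$. Its reduced length is also at least $N/2$, hence at least $(1-2\Lambda^{-1-\varepsilon})D$. The leftover parts cover a distance at most $N+m\le s_{j+2}$. This proves (4.2).

Since $j\le\Lambda$, we have $\beta^j=1-o(1)$. The lemma follows from $d_j\ge(1-\lambda)d_{j-4}$ and (4.2) at rank $j-4$. □

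4.3. *Coordinates attached to scales.* We use the following theorem [8, 19]. For every planar graph with positive edge lengths and every $h>0$, there is a random partition of the vertices into sets of diameter less than $h$, such that each vertex is, with probability at least $1/2$, at distance at least $ch$ from the complement of its part. The constant $c$ is absolute.

For each power of two $1\le h\le n$, let $j\ge0$ be the largest integer with $s_j\le10h$. Take such a partition for $d_j$ at scale $h/2$, and give its parts independent random signs. For $v$ in a part $U$, set
$$\psi_h(v)=\operatorname{sign}(U)\min\{d_j(v,U^c),\,d_j(v,I_j),\,h\}.$$
We view $\psi_h(v)$ as an element of $L_p$.

Along an edge $e$, the function $\psi_h$ varies by at most $2\rho_j(e)$. It does not vary unless $e$ is active at rank $j$. In each residue class modulo 4, the weights of $e$ at its active ranks decrease geometrically with ratio $1-\lambda$. So, for adjacent $v,v'$,
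$$\sum_h\|\psi_h(v)-\psi_h(v')\|^p\le C\lambda^{-1}\log M.\tag{4.3}$$

Suppose that $h\le d(x,y)<2h$ and $d(x,\mathcal K_j)\ge h/100$. By Lemma 4.2, $x$ and $y$ lie in different parts, and $d_j(x,I_j)\ge h/400$. Hence
$$\|\psi_h(x)-\psi_h(y)\|\ge ch.\tag{4.4}$$

4.4. *Coordinates attached to cores.* Let $P$ be a nonempty core of rank $i$. For an edge $e$, set $\rho_P(e)=\rho_k(e)$, where $k$ is the largest integer with $k\equiv i\pmod4$ and $s_k\le2d(e,P)+1$. Let $d_P\le d$ be the associated path metric.

Let $x\in P$ and $d(x,y)=D\ge1$. Until it reaches distance $D$ from $x$, a path from $x$ has weights at least $\rho_k$, where now $k\equiv i\pmod 4$ is largest with $s_k\le3D$. Lemma 4.2 therefore gives $d_P(x,y)\ge D/2$.

For $v\in P$, let $z(v)$ be its position along the road, and put
$$F_P(v)=s_i\big(\cos(z(v)/s_i),\,\sin(z(v)/s_i)\big).$$
Put $F_P(v)=0$ if $d(v,P)\ge s_i/3$. This partial function is 6-Lipschitz for $d_P$. Extending each coordinate, we get a function $F_P$ into $\mathbb R^2$ that is 9-Lipschitz for $d_P$, and hence for $d$.

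Fix an edge $e$ and a residue class modulo 4. Let $P_1,P_2,\dots$ be the cores with rank in this class for which $F_P$ varies along $e$. Then $d(e,P_m)<s_{i_m}/3$, where $i_m$ is the rank of $P_m$. By (4.1) these ranks are distinct, say $i_1<i_2<\cdots$, and $d(e,\mathcal K_{i_m})\ge s_{i_m}/2$.

Thus $e$ is active at each rank $i_m$, and $2d(e,P_{m+1})\ge s_{i_m}$. It follows that $\rho_{P_{m+1}}(e)\le(1-\lambda)^m$. So, for adjacent $v,v'$,
$$\sum_P|F_P(v)-F_P(v')|^p\le C\lambda^{-1}.\tag{4.5}$$

4.5. *Proof of the upper bound.* Let $F$ be the $\ell_p$-sum of all the $\psi_h$ and $F_P$. By (4.3) and (4.5), its Lipschitz constant is at most $C(\lambda^{-1}\log M)^{1/p}\le\Lambda^{1/(2p)+2\varepsilon}$.

Let $h\le d(x,y)<2h$, with $j$ as in Section 4.3. If $x$ or $y$ is at distance at least $h/100$ from $\mathcal K_j$, then (4.4) applies. Otherwise choose $x',y'\in\mathcal K_j$ within $h/100$ of $x$ and $y$. Then
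$$0.9h\le d(x',y')\le2.1h<0.3\,s_{j+1}.$$
By (4.1), $x'$ and $y'$ lie in the same core $P$. Since roads are geodesics, $|F_P(x')-F_P(y')|\ge d(x',y')/2$. Therefore $|F_P(x)-F_P(y)|\ge0.45h-0.18h$.

In all cases $\|F(x)-F(y)\|\ge c\,d(x,y)$. As $\varepsilon$ is arbitrary, the upper bound follows. □

**5. Proof of Proposition 3.3.** We first bound the probability that a chain starts at the root. Rerooting extends this bound to all starting points in a window, and the independence of successive levels then controls all paths at once.

5.1. *Confinement.* A level $k$ is a *cut level* of a path from $x$ if the path reaches the label $-k$ and all its later labels are smaller. A level that is reached but is not cut forces an upward step to or from that label. So the number of such levels is at most the defect.

Let $w=300K\delta^2$. We call level $k$ *$(\delta,K)$-regular* if:

(a) $E_k(\delta)$ is covered by $K$ intervals of at most $\delta^2$ vertices;

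(b) either $Z_k\le3w$, or the following holds for every path from $x$ with defect at most $\delta$ and cut level $k$. After time $\tau_k$, and as long as its labels exceed $-k-2\delta$, the path stays in the map of the interval of $2w+1$ vertices centered at its position at time $\tau_k$.

LEMMA 5.1. $\sum_{k\ge\delta}\mathbb P^\circ(k\text{ is not }(\delta,K)\text{-regular})\le C\delta^{-1}e^{-cK}$.

PROOF. Let $k'=k+2\delta$. By Lemma 2.3, we may assume that $E_k(\delta)$ and $E_{k'}(\delta)$ are covered as in (a). We choose the coverings measurably with respect to $\mathcal F_k$ and $\mathcal F_{k'}$. We may also assume $Z_k>3w$.

By (2.1) and binomial estimates, the following two properties hold outside an event of probability at most $C\theta_ke^{-cK}$.

- The intervals covering $E_{k'}(\delta)$ carry at most $9K$ trees of depth at least $\delta$.
- On each side of each interval covering $E_k(\delta)$, the next $w-\delta^2$ vertices carry at least $11K$ trees of depth at least $3\delta$.

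These error terms have the required sum over $k\ge\delta$.

By the first property, $\pi_{-k-3\delta}$ takes at most $10K$ values on the first corners of the vertices of $E_{k'}(\delta)$.

Suppose that a path violates (b). Say that an edge *passes over* a corner $c$ if $c$ lies in the contour interval from the starting corner of the edge to its successor. By the second property, the path uses edges that pass over the first corners of $11K$ trees of depth at least $3\delta$ rooted on $\mathcal L_k$. All these edges have labels at most $-k$.

If such an edge passes over $c$, its lower end lies on the ray of $c$. Follow the path up to this end, and then follow the ray. This gives a path from $x$ with defect at most $\delta$, so the ray of $c$ goes through the first corner of a vertex of $E_{k'}(\delta)$. But the $11K$ rays reach the label $-k-3\delta$ in different trees, a contradiction. □

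5.2. *Chains from the root.*

LEMMA 5.2. *For all $a,\varepsilon,A>0$ there is $q$ such that, for every $(a,\varepsilon)$-admissible triple,*
$$\mathbb P^\circ(\text{a chain starts at }x)\le\Lambda^{-A}\delta^{-2}.$$
*The restriction $R\le n^2$ is not needed here.*

PROOF. Note that $\delta\le\Lambda^{-\varepsilon}t$. Let $K=\lceil\Lambda^{\varepsilon/4}\rceil$ and $q=2m+1$. Choose an independent uniform residue modulo $2\delta$, and call *grid levels* the levels of $[\delta,R+2\delta]$ in this class.

Given a chain, with probability at least $1/2$ all the grid levels that it reaches are cut levels. By Lemma 5.1, the event that some grid level is irregular has measure at most $C\delta^{-2}e^{-cK}$.

If (a) holds at level $k$, let $W_k$ be the set of vertices of $\mathcal L_k$ within $3w$ places of the covering intervals. Otherwise let $W_k$ be empty. Let $B_k$ be the event that $W_k$ carries a tree of depth at least $t$. Then $B_k\in\mathcal F_{k+t}$ and
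$$\mathbb P(B_k\mid\mathcal F_k)\le CK^2\delta^2/t^2.$$

Suppose that all grid levels are regular, and that all those reached by the chain are cut. At most one of the $q$ forks has label above $-3\delta$. Each of the others has its label in $(-k-2\delta,-k]$ for a grid level $k$, and is visited before $\tau_{k+2\delta}$. By (b) it lies in a tree rooted on $W_k$, so $B_k$ occurs.

Keeping every second fork, we find $m$ grid levels, at least $t$ apart, at which $B_k$ occurs. Each $B_k$ implies $Z_\delta>0$. Successive conditioning and a sum over the levels give
$$\tfrac12\,\mathbb P^\circ(\text{a chain starts at }x)\le C\delta^{-2}e^{-cK}+\theta_\delta\,(CK^2\delta R/t^2)^m.$$
Since $K^2\delta R/t^2\le C\Lambda^{-\varepsilon/2}$, it suffices to take $m$ large. □

5.3. *Chains in a window.* From now on $w=300\Lambda^2R^2$. A *window* is a sequence of $3w$ independent trees with law $\mathbb P$, together with its map. Call a vertex *deep* if it has a descendant whose label is smaller by $t$.

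The window is *bad* if its map contains a path with the following properties. The path starts at a root, all its labels exceed $-2R$, and some subpath satisfies the definition of a chain with deep vertices in place of forks. This event depends only on the trees cut at depth $3R$.

LEMMA 5.3. *For all $a,\varepsilon,A>0$ there is $q$ such that, for every $(a,\varepsilon)$-admissible triple, a window is bad with probability at most $\Lambda^{-A}$.*

PROOF. Let $k=\lceil11\sqrt w\rceil$. By (2.1),
$$\theta_k/4\le\theta_{2k}\le\mathbb E[\min(1,\theta_kZ_k)]\le\theta_k/8+\mathbb P(Z_k>k^2/16).$$
Hence $\mathbb P(Z_k\ge6w)\ge c/w$. On this event, the first $3w$ trees on $\mathcal L_k$ form a window.

Independently of this window, with probability at least $c$, one of the next $3w$ trees has depth at least $3R$. Then the deep vertices of the window with relative label above $-2R$ are $t$-forks of $T$. So
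$$\mathbb P(\text{the window is bad})\le Cw\,\mathbb P(\text{the map of }T\text{ contains a chain}).\tag{5.1}$$

Let $m_0=w^2\Lambda^{2A+2}\le n^{10}$. The event $|T|>m_0$ contributes at most $C\Lambda^{-A-1}$ to the right side of (5.1). The exceptional event of Lemma 2.4(i) is negligible.

Outside these two events, suppose that a chain starts at $v$. Its labels spread over more than $2\delta$, so $B(v,\delta)$ is not the whole map, and it contains at least $\Lambda^{-8}\delta^4$ vertices of $T$. Each of these vertices starts a chain for the triple $(3\delta,t,2R)$.

By (2.2) and Lemma 5.2 with exponents $(a+1,\varepsilon/2,A')$, the remaining contribution to (5.1) is at most
$$Cw\,\frac{m_0}{\Lambda^{-8}\delta^4}\,\Lambda^{-A'}\delta^{-2}=C\,(w/\delta^2)^3\Lambda^{2A+10-A'}.$$
Since $w/\delta^2\le C\Lambda^{2a+2}$, it suffices to take $A'$ large. □

5.4. *End of the proof.* Let $N=\Lambda^{b+3}R$. Cover a path by stretches of length $2N$ that overlap by half. It suffices to prove the bound $C(\Delta/R+\Lambda^3)$ for paths of length at most $2N$. If the path starts at $o$, its defect is at least its length and there is nothing to prove. Otherwise, root the tree at its starting vertex $x$.

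By Lemmas 2.3 and 5.1 and the transfer principle, we may assume two properties for all origins, root corners and values of $R$. Every level $k\ge R$ is $(R,\Lambda^2)$-regular, and every $E_k(2N)$ is covered by $\Lambda^2$ intervals of at most $4N^2$ vertices.

Fix a residue modulo $R$, and call grid levels the levels of $[2R,2N]$ in this class. Suppose that $Z_k>3w$ and that $E_k(2N)$ is covered as above. We can then choose at most $\Lambda^{2b+7}$ windows on $\mathcal L_k$, measurably with respect to $\mathcal F_k$, so that each interval of $2w+1$ vertices centered on $E_k(2N)$ lies in one of them.

Call the grid level $k$ *exceptional* if $0<Z_k\le3w$ or if one of its windows is bad. By (2.3), at most $C\Lambda^3$ grid levels are of the first kind.

For the second kind, apply Lemma 5.3 with $A=3b+11$. The event that $k$ has a bad window belongs to $\mathcal F_{k+3R}$. Its conditional probability given $\mathcal F_k$ is at most $\Lambda^{-b-4}$, and there are at most $2\Lambda^{b+3}$ grid levels. Treating every third level separately, we see that $3\Lambda^2$ such events occur with probability at most $3(2/\Lambda)^{\Lambda^2}$.

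By the transfer principle, w.o.p. there are at most $C\Lambda^3$ exceptional levels, for all origins, root corners, triples and residues.

Now take a path with defect $\Delta$. Choose the residue so that at most $\Delta/R$ of the grid levels it reaches are not cut. Divide the path into *sections* at the hitting times of the levels in this class, section $k$ starting at $\tau_k$.

Suppose that the grid level $k$ is cut and not exceptional, and that the sections $k-R$, $k$ and $k+R$ have total defect at most $R$. Reroot the tree at the position of the path at time $\tau_{k-R}$. This vertex lies in $O_k\setminus\mathcal L_k$, so the line $\mathcal L_k$ and its subtrees do not change.

By regularity for the new root, between $\tau_k$ and $\tau_{k+2R}$ the path stays in one of the chosen windows. A chain starting in section $k$ would lie in this time range, and its forks would be deep. The window would then be bad. So no chain starts in section $k$.

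There remain at most $C(\Delta/R+\Lambda^3)$ sections. Their total duration is at most $R$ times their number, plus $\Delta$. This proves Proposition 3.3. □

**6. The lower bound.** Fix a small $\varepsilon>0$ and let $\eta=\Lambda^{-1/2}$. We show that every long ray has many cheap and wide detours, and then use uniform convexity.

6.1. *Detours along a ray.* Let $\gamma$ be the ray of the root corner, and let $L=d(x,o)$. For $1\le k<L$, the vertex $\gamma(k)$ is the first vertex of $\mathcal L_k$. Let $r\ge\Lambda^5$ and $\delta=\eta r$.

Say that there is a *detour at level $k$* if $Z_k\ge\delta^2$, exactly one of the first $\delta^2$ trees on $\mathcal L_k$ has depth at least $\delta$, and this depth lies in $[r,2r)$.

Assume this, and assume $k+2r<L$. Let $\gamma'$ be the ray of the last root corner of the tall tree, parametrized by the level. The ray of its first root corner meets $\gamma$ at level $k+\delta$. The tall tree separates $\gamma$ from $\gamma'$ at level $k+r$, and it does not reach level $k+2r$. Thus
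$$d(\gamma(k),\gamma'(k))\le2\delta,\qquad\gamma(k+r)\ne\gamma'(k+r),\qquad\gamma(k+2r)=\gamma'(k+2r).\tag{6.1}$$

The detour is *wide* if $d(\gamma(k+h),\gamma'(k+h))\ge u:=\Lambda^{-5\varepsilon}r$ for some $0\le h\le r$. For $1\le i\le L/(10r)-1$, the $i$th *band* is the set of levels $[10ir,10ir+r)$.

LEMMA 6.2. *W.o.p., for every origin, every root corner and every $r\ge\Lambda^5$ with $L\ge\Lambda^5r$, at least $c\eta L/r$ bands contain a wide detour.*

PROOF. We first work under $\mathbb P$. Let $k_0=10ir$, and condition on $\mathcal F_{k_0}$, assuming $Z_{k_0}\ge r^2$. Let $X$ count the detours at the levels $k\in[k_0,k_0+r)$ with $k\equiv k_0\pmod\delta$.

The population survives to level $k_0+2r$ with probability at least $c$. If $Z_k<\delta^2$, it does so with probability at most $\delta^2\theta_r=o(1)$. So $Z_k\ge\delta^2$ with probability at least $c$, and (2.1) gives
$$\mathbb EX\ge c\,(r/\delta)\,\delta^2/r^2=c\eta.$$

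For $k<k'$, a detour at $k$ requires one of $\delta^2$ given trees to reach level $k'$, and this event belongs to $\mathcal F_{k'}$. Detours at both levels therefore occur with probability at most $\delta^2\theta_{k'-k}\cdot\delta^2\theta_r$. Summing, we get $\mathbb EX^2\le C\eta$. Hence $X>0$ with conditional probability at least $c\eta$.

The variable $X$ is $\mathcal F_{k_0+3r}$-measurable. By (2.3), all but $C\Lambda^2$ bands have $Z_{k_0}\ge r^2$, and $\eta L/r\ge\Lambda^4$. A Chernoff bound for adapted trials, a union bound over $L$ and the transfer principle show that, w.o.p., at least $c\eta L/r$ bands contain a detour. Select one detour in each of these bands.

It remains to discard the selected detours that are not wide. Apply Proposition 3.3 with $a=b=1$ to the triple $(\Lambda^{-4\varepsilon}r,t,r)$, where $t=\Lambda^{-\varepsilon}r$.

Consider a detour at $k$ that is not wide, and let $h\le r/2$. A shortest path from $\gamma(k+h)$ to $\gamma'(k+h)$ has length less than $u$. It contains a $t$-fork, since otherwise Lemma 2.2 would give $\gamma(k+r)=\gamma'(k+r)$. Insert in $\gamma$ round trips along these paths for $h=0,2t,\dots,2(q-1)t$. This creates a chain and adds at most $2qu$ to the defect.

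Do this for all the $m$ selected detours that are not wide. The chains start at times more than $r$ apart, so Proposition 3.3 gives
$$m\le C\big(mqu/r+\Lambda^{-1}L/r+\Lambda^3\big).$$
Since $u/r\to0$, we get $m=o(\eta L/r)$. □

6.2. *Proof of the lower bound.* Let $F:\mathbf q_n\to L_p$ satisfy $d(x,y)/D\le\|F(x)-F(y)\|\le d(x,y)$. We may assume $D\le\Lambda$. For $r\le n^{1/5}$, set
$$\kappa(r)=\max\big\{\|F(x)-F(y)\|/d(x,y):\ d(x,y)\ge r\big\}.$$
This is a nonincreasing function with values in $[1/\Lambda,1]$. There are at least $c\Lambda/\log\Lambda$ scales $r=\Lambda^{5j}$, $j\ge1$, with $\Lambda^5r\le n^{1/5}$. So one of them satisfies
$$\kappa(\Lambda^5r)\ge(1-\Lambda^{-1+\varepsilon})\kappa,\qquad\text{where }\kappa=\kappa(r).$$
Choose a pair $(x,o)$ attaining $\kappa(\Lambda^5r)$, and apply Lemma 6.2 to it.

Select one wide detour in each band that has one. With $k$ and $h$ as in the definition of a wide detour, put
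$$y=\gamma(k+h-3r),\quad v=\gamma(k+h),\quad v'=\gamma'(k+h),\quad z=\gamma(k+h+3r).$$
The segments $[y,z]$ of $\gamma$ are disjoint, and the gaps left by them have length at least $r$. By the triangle inequality along $\gamma$,
$$\sum\big(6r\kappa-\|F(y)-F(z)\|\big)\le\Lambda^{-1+\varepsilon}\kappa L.$$
The sum has at least $c\eta L/r$ terms. So one detour satisfies
$$\|F(y)-F(z)\|\ge6r\kappa\,(1-C\Lambda^{-1/2+\varepsilon}).$$

By (6.1), the distances from $v$ and $v'$ to $y$ and $z$ all lie in $[3r,3r+2\delta]$. Hence $F(v)$ and $F(v')$ are within $3r\kappa(1+\eta)$ of both $F(y)$ and $F(z)$.

The space $L_p$ is uniformly convex with power $\bar p$ [7]. That is, if $\|f\|,\|g\|\le1$ and $\|f+g\|\ge2(1-\vartheta)$, then $\|f-g\|\le C\vartheta^{1/\bar p}$. So both $F(v)$ and $F(v')$ are within $Cr\Lambda^{(-1/2+\varepsilon)/\bar p}$ of $(F(y)+F(z))/2$. Therefore
$$\Lambda^{-5\varepsilon}r/D\le\|F(v)-F(v')\|\le Cr\Lambda^{(-1/2+\varepsilon)/\bar p},$$
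and $D\ge c\Lambda^{1/(2\bar p)-6\varepsilon}$. This completes the proof of Theorem 3.1. □

**7. Conclusion.**

7.1. *The role of the two trees.* The distortion is governed by the forks, that is, by the gluings of corners whose rays stay apart for a long time. Proposition 3.3 says that these gluings are expensive to use repeatedly. Lemma 6.2 says that they are available at the rate suggested in the Introduction. The two estimates meet at $\eta=(\log n)^{-1/2}$.

7.2. *Other models and finer orders.* Section 4 is deterministic. It uses only planarity, the packing bound (2.4), and Lemmas 3.4 and 3.5. We expect the same exponent for triangulations and other maps with small faces, but we have not proved these inputs for them. We also do not determine the factor $(\log n)^{o(1)}$, or the order of $c_1(\mathbf q_n)$.

## APPENDIX

**A.1. Proof of Lemma 2.3.** Suppose that $Z_k=m\ge1$, and let $\mathsf t$ be the tree cut at $\mathcal L_k$. It has probability $\frac12 12^{-|\mathsf t|}2^m$.

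The quadrangulation of $\mathsf t$ consists of $O_k$ and of an origin joined once to each vertex of $\mathcal L_k$. So $O_k$ is a quadrangulation with a boundary. It has $f=|\mathsf t|-m$ inner faces and an external face of degree $2m$. Along the external face, the vertices of $\mathcal L_k$ appear once each, and they alternate with vertices of label $-k+1$. The probability of $\mathsf t$ can be written
$$\tfrac12\,12^{-f}\,8^{-m}\,(4/3)^m.\tag{A.1}$$

We use two classical facts on quadrangulations with a general boundary of length $2P$, rooted at an external corner and weighted by $12^{-f}$ (see [5, 2]).

- Their total weight is $W_P=2^{P+1}(2P)!/(P!\,(P+2)!)$. In particular, $\sum_{P\ge0}W_P8^{-P}=4/3$.
- Mark a vertex, and record the increments of the distance to it along the boundary. Each $\pm1$ bridge of length $2P$ is obtained with total weight $2^P$.

Graft a quadrangulation with a boundary in the external corner of each vertex of $\mathcal L_k$. By the first fact, this distributes the factor $(4/3)^m$ in (A.1), and a resulting map of boundary length $2P$ receives the weight $\frac12 12^{-f}8^{-P}$. Mark it at $x$, and root it at an external corner closest to $x$.

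Such a map comes from at most $2\deg_T(x)$ choices of $k$, $\mathsf t$ and the grafts. Indeed, once we know the parity class of $\mathcal L_k$ along the boundary, we recover $O_k$ as the piece containing $x$ after cutting at the boundary vertices of this class. It remains only to choose the root corner of $\mathsf t$ at $x$. The factor $\deg_T(x)$ is cancelled by the density of $\mathbb P^\circ$.

Grafting does not change distances in $O_k$, and every boundary vertex is at distance at least $k-1$ from $x$. If the covering in the lemma is impossible, the boundary distance is therefore within $\delta+1$ of its minimum at $K+1$ times spaced by at least $\delta^2$.

By the second fact, each nonnegative bridge of length $2P$ has weight $2^P8^{-P}=2^{-2P}$. So the sum in the lemma is at most twice the probability that a simple random walk from 0 visits $[0,\delta+1]$ at $K+1$ such times before it hits $-1$.

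The walk survives $\delta^2$ steps with probability at most $C/\delta$. From any point of $[0,\delta+1]$, it hits $-1$ within $3\delta^2$ steps with probability at least $c$. The strong Markov property gives the bound $C\delta^{-1}e^{-cK}$. □

**A.2. Proof of Lemma 2.4.** (i) Let $V=\lceil\Lambda^{-8}r^4\rceil$. We may assume $V\ge2$ and $r\le n^{11}$. Under $\mathbb P$, the contour of $T$ is a stopped simple random walk. Apply Hoeffding's inequality first to the heights and then to the labels. Outside an event of probability $O(e^{-c\Lambda^2})$, the first $2V$ steps stay below height $\Lambda\sqrt{2V}$, and their labels are bounded in absolute value by $\Lambda^{3/2}(2V)^{1/4}\le r/5$.

The rays of two corners in this stretch meet no later than one unit below its minimal label. So the stretch lies in $B(x,r)$. Either it contains $V$ distinct vertices, or it is the whole contour, in which case $B(x,r)$ is the whole map. Rerooting and a union bound over sizes, corners and radii prove (i).

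(ii) Give the root the label $j\ge1$, and let $Y$ count the vertices with label at most $r$. Put $z=1+1/(32r^4)$, $G_0=0$ and
$$G_j=\mathbb E\big[z^Y;\ \text{all labels are positive}\big].$$
Write $\bar G_j=(G_{j-1}+G_j+G_{j+1})/3$. Decomposing at the root, $G$ is the increasing limit of the iterates, started from 0, of
$$G_j\longmapsto z^{\mathbf 1\{j\le r\}}/(2-\bar G_j),\qquad j\ge1.$$

Let $a_j=\frac12(j+r)^{-2}$ for $j\ge0$. For $j\ge1$ we have $\bar a_j-a_j\ge(j+r)^{-4}$ and $\bar a_j\le2a_j$. Hence
$$(1-a_j)(1+\bar a_j)\ge1+\tfrac12(j+r)^{-4}\ge z^{\mathbf 1\{j\le r\}}.$$
All the iterates are therefore bounded by $1-a_j$, and $G_j\le1$.

When $T$ has depth $j-1$, the shifted labels are the distances to $o$, and $|B(o,r)|=Y+1$. Markov's inequality gives
$$\mathbb P\big(\text{depth}=j-1,\ |B(o,r)|>\Lambda^2r^4+1\big)\le z^{-\Lambda^2r^4}\le e^{-c\Lambda^2}.$$
The transfer principle, applied to all $j,r\le n+1$, proves (ii). □
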